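\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\math{Z}}
\renewcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title{A Logarithm for the Sphere and the Homotopy Type of $gl_1S$}
\author{Claude}
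\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spectrum of units of the sphere at every prime, as a homotopy pullback of the sphere and its $K(1)$-localization. In particular, the additive and multiplicative infinite loop structures on the cokernel of $J$ are equivalent. The proof constructs a logarithm $gl_1S\to S$ from the transfer for a torus of large rank and the Segal conjecture. As an application we classify the infinite loop maps from $BU$, $BSO$, $BSpin$ and $BString$ to the classifying space of stable spherical fibrations.
\end{abstract}

\tableofcontents
\newpage

\section*{Introduction}

Orientation theory is the study of maps into spectra of units. An $E_\infty$-map from a Thom spectrum $MG$ to a ring $R$ is the same thing as a nullhomotopy of the composite
\[
g\stackrel{J}{\longrightarrow} gl_1S\longrightarrow gl_1R .
\]
In positive degrees $gl_1R$ has the homotopy groups of $R$, but they are assembled in a different way. To compute with it one looks for a logarithm.

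\begin{example}
If $R$ is rational, the usual power series identifies the connected covers of $gl_1R$ and $R$.
\end{example}

\begin{example}
If $R$ is $K(n)$-local, the Bousfield--Kuhn functor provides a $K(n)$-equivalence $gl_1R\to R$. Rezk \cite{Rez} expressed it in terms of Hecke operators.
\end{example}

\begin{example}
For topological modular forms, the logarithms of heights one and two differ by the Atkin operator \cite{AHR}. Wilson \cite[\S3.2]{Wil} deduced a pullback square
\[
\xymatrix{
L_{K(1)\vee K(2)}gl_1tmf^\wedge_p\ar[r]\ar[d] & Tmf^\wedge_p\ar[d]\\
L_{K(1)}tmf\ar[r]^{1-U_p} & L_{K(1)}tmf .
}
\]
He singled out the top map, a logarithm whose target is not monochromatic, as calling for an explanation.
\end{example}

Much more is now known about the targets $gl_1R$ and their orientations \cite{Sen, BSY, LL}. The spectrum in the middle, $gl_1S$, occurs in all of these problems, and its suspension classifies stable spherical fibrations. It has nevertheless been used almost entirely through its $K(1)$-localization.

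Here is what was known about the rest of it. Sullivan split the space $SG$ as $\operatorname{Im}J\times \operatorname{Cok}J$. Tornehave made this a splitting of infinite loop spaces at odd primes \cite[Ch.~VIII]{May}, and Madsen showed that this cannot be done at $2$ \cite{Mad}. Miller and Priddy \cite{MP} studied the cohomology of the spectrum. More recently Carmeli \cite{Cml} used the Segal conjecture to compute the strict units and the strict Picard spectrum of the sphere; see also \cite{CNY}. To our knowledge the spectrum which deloops $\operatorname{Cok}J$ has never been identified.

The purpose of this paper is to identify it, by producing the analogue of Wilson's square for the sphere itself. Fix a prime $p$. From now on $S$ is the $p$-complete sphere and $L=L_{K(1)}S$. We write
\[
\lambda: gl_1S\longrightarrow gl_1L\longrightarrow L
\]
for the map given by Rezk's logarithm. The group $\pi_0L$ is $\Z_p$ for odd $p$, and $\Z_2\oplus\Z/2$ for $p=2$.

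\begin{theorem}\label{theorem:main}
There is a map of spectra $\ell:gl_1S\to S$ and a homotopy commutative square
\[
\xymatrix{
gl_1S\ar[r]^{\ell}\ar[d]_{\lambda} & S\ar[d]\\
L\ar[r]^{\varepsilon} & L
}
\]
with the following properties. Let $P$ be the homotopy pullback of $L\stackrel{\varepsilon}{\to}L\leftarrow S$.
\begin{enumerate}
\item If $p$ is odd, then $\varepsilon=0$. The map $gl_1S\to\tau_{\ge0}P$ is an isomorphism on $\pi_n$ for $n\geq1$, and on $\pi_0$ it is onto with kernel the roots of unity $\mu_{p-1}$.
\item If $p=2$, then $\varepsilon\in\pi_0L$ is the element of order two, and $gl_1S\to\tau_{\geq0}P$ is an equivalence.
\end{enumerate}
\end{theorem}

The space $\operatorname{Cok}J$ has an additive and a multiplicative delooping,
\[
c=\tau_{\ge1}\fib(S\to L),\qquad c_\otimes=\tau_{\geq1}\fib(gl_1S\to gl_1L).
\]

\begin{corollary}\label{corollary:cok}
At every prime, $c_\otimes\simeq c$. If $p$ is odd and $j=\tau_{\geq0}L$, then
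\[
gl_1S\simeq H\mu_{p-1}\vee j\vee c .
\]
\end{corollary}

\begin{remark}
The connected cover of the units of the integral sphere is the product of its $p$-completions, so the theorem determines it as well. The map $\ell$ is chosen by a compactness argument, and we make no claim that it is unique.
\end{remark}

The theorem reduces many questions about maps into $gl_1S$ to $K$-theory. For example, we can list the $E_\infty$ Thom spectra over the classical spaces.

\begin{theorem}\label{theorem:thom}
Let $K$ be $p$-adic complex or real $K$-theory, and let $X=\tau_{\geq n}K$ with $n\geq2$.
\begin{enumerate}
\item The group $[X,\Sigma gl_1S]$ is $\Z_p\{J\}$, except in the real case at $p=2$, where it is $\Z_2\{J\}\oplus\Z/2$.
\item Let $q\in\Z_p^\times$, and in the exceptional case assume $q\equiv\pm1 \pmod 8$. Then $J\circ\psi^q\simeq J$ as maps of spectra.
\end{enumerate}
\end{theorem}

\begin{remark}
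In the complex case, part (2) is the stable Adams conjecture \cite{Fri,BK}. Our proof uses only the Adams conjecture for spaces.
\end{remark}

We now outline the argument. The spectra $gl_1R$ and $R$ agree in any range of degrees $[k,2k-1]$, a fact exploited by Mathew and Stojanoska \cite{MS}. The transfer for a torus $T$ of rank $k$ raises degrees by $k$, and so moves the first $k$ homotopy groups of $gl_1S$ into such a range. The Segal conjecture lets us come back down. We obtain a map of spaces
\[
\xymatrix{
\Omega^\infty\Sigma^kgl_1S\ar[r]^-{\tr} & GL_1(S^{BT})\ar[r]^-{u-1} & \Omega^\infty S^{BT}\ar[r]^-{r} & \Omega^\infty\Sigma^kS,
}
\]
and its $k$-fold loop map $\ell_k$ is our approximation to $\ell$.

In \S1 we collect what we need about the cokernel of $J$ and Burnside rings. In \S2 we construct $r$. This is a form of the Segal conjecture for tori, for which see \cite{Fes,CDD}; we derive what we use from the case of finite groups. In \S3 we compute $\ell_k$ on Burnside rings. The answer involves the same M\"obius function as Rezk's formula at height $k$. In \S4 we show that $\ell_k$ is an equivalence on $\operatorname{Cok}J$, by an index calculation modelled on Oliver's treatment of the logarithm on $p$-adic group rings \cite{Oli}. In \S5 we let $k$ tend to infinity and prove the results stated above.

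\section{Background on Units and Burnside Rings}

Suspension spectra are $p$-completed, and $BG_+$ also denotes the suspension spectrum of that space. Homology has coefficients in $\F_p$. For a spectrum $Y$ and a space $Z$ we write $Y^Z$ for the spectrum of maps from $Z_+$ to $Y$.

\subsection{Units and the cokernel of $J$}

For an $E_\infty$-ring $R$, the map $u\mapsto u-1$ induces isomorphisms
\begin{equation}\label{eq:shift}
\pi_n gl_1R\cong\pi_nR,\qquad n\geq1,
\end{equation}
natural in $E_\infty$-maps, which we use without further mention. Let $SG$ be the identity component of $GL_1S$, and $Q_0S^0$ the zero component of $\Omega^\infty S$.

We recall the homotopy of $L$ \cite[\S8]{Rav}. For $n\geq2$ the group $\pi_nL$ is finite and $\pi_nS\to\pi_nL$ is onto. For odd $p$ we have $\pi_1L=\pi_2L=0$. For $p=2$,
\[
\pi_0L=\Z_2\oplus\Z/2\{\omega\},\qquad \pi_1L=\Z/2\{\eta,\eta\omega\},\qquad\pi_2L=\Z/2\{\eta^2\},
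\]
with $\omega^2=0$ and $\eta^3\neq0$. It follows that $\pi_nc$ is the kernel of $\pi_nS\to\pi_nL$ for $n\geq1$. Put $C=\Omega^\infty c$, and let $i:C\to Q_0S^0$ be the canonical map.

\begin{theorem}[Sullivan, Hodgkin--Snaith]\label{theorem:sullivan}
There is a map of spaces $\operatorname{Im}J\to SG$, through which $J:SO\to SG$ factors, whose product with $1+i$ is an equivalence
\[
\operatorname{Im}J\times C\longrightarrow SG .
\]
The reduced $K(1)$-homology of $C$ is zero.
\end{theorem}

See \cite[Ch.~V]{May}, \cite[Ch.~5]{MM} and \cite{HS}. The space $\operatorname{Cok}J$ of these references agrees with $C$. Indeed, being $K(1)$-acyclic it maps to $C$, and the two spaces have the same homotopy groups as subgroups of $\pi_*S$.

The map $\lambda$ exhibits $L$ as the $K(1)$-localization of $gl_1S$ \cite{Rez}. We need its effect on homotopy groups. The $p$-adic logarithm is extended to $\Z_p^\times$ by sending roots of unity to zero.

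\begin{lemma}\label{lemma:lambda}
\begin{enumerate}
\item For $n\geq2$, the map $\lambda:\pi_ngl_1S\to\pi_nL$ is onto, with kernel $\pi_nc$.
\item For $u\in\Z_p^\times$ we have $\lambda(u)=\frac{p-1}{p}\log u$ modulo torsion.
\item If $p=2$, then $\lambda(-1)=\omega$ and $\lambda(\eta)=\eta\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it is enough to show that $\pi_ngl_1L\to\pi_nL$ is injective, since these are finite groups of the same order. By \cite[Theorem 4.11]{AHR}, the map $gl_1L\to L_1gl_1L$ is an isomorphism on $\pi_n$ for $n\geq3$. The $K(1)$-localization is the $p$-completion of the $L_1$-localization, and completion is injective on a homotopy group which is a finite $p$-group. This settles $n\geq3$. The case $n=2$ arises only for $p=2$. It follows from the case $n=3$, because the generator has nonzero composite with the Hopf map $S^3\to S^2$.

Part (2) is Rezk's formula \cite{Rez}. For (3), the Adams conjecture gives a cofiber sequence
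\[
KO_2\stackrel{1-\psi^3}{\longrightarrow}KO_2\stackrel{J}{\longrightarrow}\Sigma L_{K(1)}gl_1S ;
\]
see \cite[\S2.5]{Wil}. The first map is zero on $\pi_1$, so $J$ is injective there. Before localization, $J$ sends the generators of $\pi_1KO$ and $\pi_2KO$ to $-1$ and $\eta$. Hence $\lambda(-1)$ is a nonzero torsion class, and $\lambda(\eta)=\eta\lambda(-1)$.
\end{proof}

\subsection{Transfers and the Segal conjecture}

Let $T=(\mathbb{R}/\Z)^k$. For $m\geq1$ let $D_m=T[p^m]$ be its subgroup of $p^m$-torsion points. The letter $G$ denotes a finite $p$-group.

Suppose that $\Gamma$ is a finite group or a product of a torus and a finite group, and that $\Gamma'$ is a closed subgroup of codimension $e$. The invariant framing of $\Gamma/\Gamma'$ defines a stable map $\Sigma^eB\Gamma_+\to B\Gamma'_+$ \cite[Ch.~IV]{LMS}. For every spectrum $Y$ we get a transfer
\[
\tr_{\Gamma'\to\Gamma}:\Sigma^eY^{B\Gamma'}\longrightarrow Y^{B\Gamma}.
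\]
Transfers are natural in $Y$, transitive, and compatible with base change. We write $\tr^+$ when $Y=S$ and $\tr^\times$ when $Y=gl_1S$. For an abelian group $E$ of dimension $e$, the \emph{norm}
\[
\Nm:\Sigma^eBE_+\longrightarrow S^{BE}
\]
is adjoint to $\tr^+(1)$ for the diagonal $E\to E\times E$.

Let $\A(G)$ be the Burnside ring of $G$ tensored with $\Z_p$. For $x\in\A(G)$ and $H\leq G$, the \emph{mark} $x(H)\in\Z_p$ counts $H$-fixed points. Marks identify $\A(G)\otimes\Q$ with the ring of $\Q_p$-valued functions on conjugacy classes of subgroups, and all the marks of $x$ are congruent modulo $p$ \cite{tD}. We define $\log:\A(G)^\times\to\A(G)\otimes\Q$ one mark at a time.

\begin{theorem}[Carlsson \cite{Car}; see also \cite{LMM,MSZ}]\label{theorem:segal}
\begin{enumerate}
\item We have $\pi_0S^{BG}=\A(G)$. Geometric fixed points define an $E_\infty$-map $\phi:S^{BG}\to S$. For a finite $p$-group $D$, the induced map $\A(D\times G)\to\A(D)$ takes a finite set to its $G$-fixed points.
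\item For a finite abelian $p$-group $D$, norms followed by inflations give an equivalence
\[
\bigvee_{M\leq D}B(D/M)_+\longrightarrow S^{BD}.
\]
\item The $\Z_p$-module $[BG_+,BT_+]$ is spanned by the composites of the transfer $BG_+\to BH_+$ with $B\psi$, where $H\leq G$ and $\psi:H\to T$ is a homomorphism.
\end{enumerate}
\end{theorem}

For finite $p$-groups, $\tr^+$ is induction on Burnside rings and $\tr^\times$ is multiplicative induction. We need only one case of the formula for the marks of the latter \cite[\S5.13]{tD}. If $D$ is abelian, and $W\leq D\times G$ has image $\overline W$ in $D$, then
\begin{equation}\label{eq:tensor}
\big(\tr^\times_{G\to D\times G}x\big)(W)=x(W\cap G)^{[D:\overline W]}.
\end{equation}

Finally, for $U\leq T[p]$ of rank $a$, put $\mu(U)=(-1)^ap^{a(a-1)/2}$. This is the M\"obius function of the subgroup lattice of $D_m$, and that function vanishes on the subgroups not contained in $T[p]$. Hence the coefficient of the free orbit $[D_m]$ in $f\in\A(D_m)\otimes\Q$ is
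\begin{equation}\label{eq:free}
\frac{1}{|D_m|}\sum_{U\leq T[p]}\mu(U)f(U).
\end{equation}
The $q$-binomial theorem gives, for every integer $s$,
\begin{equation}\label{eq:binomial}
\sum_{U\leq T[p]}\mu(U)|U|^s=\prod_{a=0}^{k-1}(1-p^{s+a}).
\end{equation}
This is a $p$-adic unit if $s\geq1$. It vanishes for $s=0$, and for $s=-1$ when $k\geq2$.

\section{The Free Part of the Cohomotopy of a Torus}

For a homomorphism $\chi:G\to T$, let $\sigma_\chi$ be the automorphism $(t,g)\mapsto(t\chi(g),g)$ of $T\times G$. The aim of this section is the following theorem.

\begin{theorem}\label{theorem:r}
There is a map of spectra $r:S^{BT}\to\Sigma^kS$ with these properties.
\begin{enumerate}
\item The composite $r\circ\Nm:\Sigma^kBT_+\to\Sigma^kS$ is induced by $BT\to\ast$.
\item For $1\neq U\leq T[p]$, the composite of $r$ with inflation from $S^{B(T/U)}$ is null.
\item For $y\in\pi_kS^{B(T\times G)}$, the element $r(y)\in\A(G)$ has mark
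\[
r(y)(G)=\sum_{\chi:G\to T}r(\phi\,\sigma_\chi^*y).
\]
\end{enumerate}
\end{theorem}

We will get $r$ by discarding everything that is inflated from a proper quotient.

\begin{definition}
For $E=D_m$ or $E=T$, the \emph{free part} $\Fr(E)$ is the cofiber of
\[
\operatorname*{hocolim}_{1\neq U\leq T[p]}S^{B(E/U)}\longrightarrow S^{BE}.
\]
\end{definition}

\begin{proposition}\label{proposition:free}
The norm induces equivalences $BD_{m+}\simeq\Fr(D_m)$ and $\Sigma^kBT_+\simeq\Fr(T)$. The restriction $\Fr(T)\to\Fr(D_m)$ is injective in homology.
\end{proposition}

\begin{proof}
Let $D=D_m$, and apply Theorem \ref{theorem:segal}(2) to each $D/U$, including $U=1$. It shows that the diagram $U\mapsto S^{B(D/U)}$ is a wedge over the subgroups $M\leq D$. The summand indexed by $M$ is the diagram freely generated by $B(D/M)_+$ at the object $M\cap T[p]$. If $M\neq1$, this object is a nontrivial subgroup, so the summand contributes nothing to the cofiber. Only $M=1$ remains, which proves the first claim.

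For each $U$, the map $\operatorname{colim}_mB(D_m/U)\to B(T/U)$ is a homology isomorphism. The homotopy colimit in the definition is finite, so $\Fr(T)=\operatorname{holim}_m\Fr(D_m)$. The terms of this tower are connective, with finite homology in each degree. Hence $H_*\Fr(T)=\lim_mH_*\Fr(D_m)$.

By base change, norms carry the transfers $\Sigma^kBT_+\to BD_{m+1\,+}\to BD_{m+}$ to the restriction maps. It remains to see that
\[
H_{*-k}(BT)\longrightarrow\lim_mH_*(BD_m)
\]
is an isomorphism, and that it is injective into each term. By the K\"unneth theorem we may assume $k=1$. In that case the maps of the tower are isomorphisms in odd degrees and zero in even degrees, and $H_{*-1}(BT)$ maps isomorphically onto the odd part of each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:r}]
Let $r$ be the composite
\[
S^{BT}\longrightarrow\Fr(T)\simeq\Sigma^kBT_+\longrightarrow\Sigma^kS .
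\]
Properties (1) and (2) hold by construction.

The maps $\phi\,\sigma_\chi^*:S^{B(T/U\times G)}\to S^{B(T/U)}$ are natural in $U$, and $(-)^{BG}$ commutes with finite homotopy colimits. So both sides of (3) depend only on the image of $y$ in
\[
\pi_k\Fr(T)^{BG}\cong[BG_+,BT_+].
\]
By Theorem \ref{theorem:segal}(3), we may assume that $y$ is the norm of the class attached to a pair $(H,\psi)$. Then $y=\tr^+_{H_\psi\to T\times G}(1)$, where $H_\psi$ is the graph of $\psi$. By (1) we have $r(y)=[G/H]$, so the left side of (3) is $1$ if $H=G$ and $0$ otherwise.

Choose $D=D_m$ containing the images of $\psi$ and of all the $\chi$. Then $y$ is the transfer to $T\times G$ of the finite $(D\times G)$-set $Z=(D\times G)/H_\psi$. Both $\sigma_\chi^*$ and $\phi$ commute with this transfer, so
\[
\phi\,\sigma_\chi^*y=\tr^+_{D\to T}\big[Z^{G_\chi}\big],
\]
where $G_\chi$ is the graph of $\chi$. The $D$-set $Z^{G_\chi}$ is one free orbit if $H_\psi=G_\chi$, and is empty otherwise. Finally $r(\tr^+_{D\to T}[D])=r(\tr^+_{1\to T}1)=1$ by (1). So the two sides agree.
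\end{proof}

\section{The Logarithm on Burnside Rings}

From now on $k\geq5$.

\begin{definition}
Let $\ell_k:GL_1S\to\Omega^\infty S$ be the $k$-fold loop map of the pointed map
\[
\xymatrix@C=2.6pc{
\Omega^\infty\Sigma^kgl_1S\ar[r]^-{\tr^\times_{1\to T}} & \operatorname{Map}(BT,GL_1S)\ar[r]^-{u-1} & \operatorname{Map}(BT,\Omega^\infty S)\ar[r]^-{r} & \Omega^\infty\Sigma^kS .
}
\]
\end{definition}

On maps out of $BG$ this induces the function
\[
\ell_k:\A(G)^\times\longrightarrow\A(G),\qquad \ell_k(x)=r\big(\tr^\times_{G\to T\times G}\,x\big).
\]
In this section we compute it.

\begin{theorem}\label{theorem:formula}
There is a unit $\gamma\in\Z_p^\times$ such that, for all $x\in\A(G)^\times$ and $H\leq G$,
\[
\ell_k(x)(H)=\gamma\sum_{\chi:H\to T}\ \sum_{U\leq T[p]}\frac{\mu(U)}{|U\chi(H)|}\,\log x(\chi^{-1}U).
\]
\end{theorem}

Here $\gamma$ is allowed to depend on $k$ and $G$.

\subsection{The multiplicative transfer from a finite subgroup}

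Fix $D=D_m$, and consider the homomorphism
\[
\kappa:\A(D)^\times\longrightarrow\Z_p,\qquad\kappa(X)=r\big(\tr^\times_{D\to T}X\big).
\]
Its additive analogue sends a finite $D$-set to the number of its free orbits. The next lemma is the only place where we compare the two transfers directly.

\begin{lemma}\label{lemma:normalize}
We have $\kappa(1+[D])\equiv1\pmod p$.
\end{lemma}

\begin{proof}
Let $R=S^{BD}$ and $F=BD_+$. The norm $F\to R$ is split injective, and it is obtained from $ED_+\to S^0$ by taking fixed points. Thus $F^0(Z)$ is an ideal of $R^0(Z)$ for each finite complex $Z$, and $1+F^0(Z)$ is a group of units. The product $F\wedge F\to F$ is the transfer for the diagonal $D\to D\times D$. It is zero in homology, since the diagonal is a proper direct factor. Therefore the composite
\[
h:R\longrightarrow\Fr(D)\simeq F\longrightarrow H\F_p\wedge F
\]
kills every product of two classes from $F$.

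Put $t=\tr^+_{D\to T}[D]$ and $y=\tr^\times_{D\to T}(1+[D])$, both in $\pi_kS^{BT}$. The image of $t$ generates $\pi_k\Fr(T)=\Z_p$, and the image of $y$ is $r(y)$ times that of $t$. By Proposition \ref{proposition:free} we have $h(\res t)\neq0$, where $\res$ is restriction to $BD$. So it suffices to prove that $h(\res y)=h(\res t)$.

Let $T'=T/D$. The pullback of $BD\to BT$ along itself is $T'\times BD$, and its two maps to $BD$ are the projection and the action $a$ of $T'$. In the group $BD$, the map $a$ is the sum of the projection and the map classifying $T\to T'$. Hence $\xi=a^*[D]\in R^0(T')$ is a norm, that is, $\xi\in F^0(T')$. By base change,
\[
\res t=\int^+\xi,\qquad \res y=\int^\times(1+\xi).
\]
The integrals denote composition with the class $S^k\to T'_+$ of the invariant framing, in the spectra $R$ and $gl_1R$ respectively.

Write $T'$ as a product of circles. For $I\subseteq\{1,\dots,k\}$, let $q_I:T'\to S^{|I|}$ project to the subtorus indexed by $I$ and then collapse to its top cell. These maps split $T'_+$ stably. By induction over the skeleta we can write
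\[
1+\xi=\prod_I(1+q_I^*b_I),\qquad b_I\in\pi_{|I|}F .
\]
The composite of $S^k\to T'_+$ with $q_I$ is $\eta^{k-|I|}$. Let $b$ be the class $b_I$ for $I=\{1,\dots,k\}$. Expanding the product and applying $h$, we find
\[
h\Big(\int^+\xi\Big)=\sum_Ih\big(b_I\eta^{k-|I|}\big)=h(b).
\]

On the other hand, $\int^\times(1+\xi)$ is the sum of the classes $(1+b_I)\,\eta^{k-|I|}$, with the products formed in $\pi_*gl_1R$. These vanish for $|I|\leq k-4$, because $\eta^4=0$. In the remaining cases $|I|\geq2$, as $k\geq5$. Multiplication by $\eta$ is then composition with an unstable Hopf map, so it is the same in $gl_1R$ as in $R$. Hence $h(\int^\times(1+\xi))=h(b)$ as well.
\end{proof}

\begin{proposition}\label{proposition:kappa}
There is a unit $\gamma\in\Z_p^\times$ such that
\[
\kappa(X)=\frac{\gamma}{|D|}\sum_{U\leq T[p]}\mu(U)\log X(U).
\]
\end{proposition}

\begin{proof}
The group $\A(D)^\times$ is the product of a finite group and a finitely generated free $\Z_p$-module, and $\log$ identifies its rationalization with $\A(D)\otimes\Q$. Homomorphisms from such a module to $\Z_p$ are $\Z_p$-linear. So $\kappa=\kappa'\circ\log$ for a linear functional $\kappa'$.

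Suppose that $X$ is inflated from $D/U$, with $1\neq U\leq T[p]$. By base change its transfer is inflated from $T/U$, so $\kappa(X)=0$ by Theorem \ref{theorem:r}(2). This applies to $X=\exp(p^N[D/M])$ for $M\neq1$ and $N$ large. Hence $\kappa'$ kills all orbits except the free one, and it is a multiple $\gamma$ of the functional \eqref{eq:free}. Finally,
\[
\log(1+[D])=\frac{\log(1+|D|)}{|D|}\,[D],
\]
and the coefficient is a unit because $p^2$ divides $|D|$. So $\gamma$ is a unit by Lemma \ref{lemma:normalize}.
\end{proof}

\subsection{The marks of the logarithm}

\begin{proof}[Proof of Theorem \ref{theorem:formula}]
Choose $D=D_m$ to contain the image of every homomorphism from a subgroup of $G$ to $T$. Since $\ell_k$ commutes with restriction, we may assume $H=G$. Put $X=\tr^\times_{G\to D\times G}(x)$, so that
\[
\ell_k(x)=r\big(\tr^\times_{D\times G\to T\times G}X\big).
\]

The automorphism $\sigma_\chi$ preserves $D\times G$ and is the identity on $T$, so it commutes with the displayed transfer. The map $\phi$ is $E_\infty$, so it induces a map of spectra $gl_1(S^{BG})\to gl_1S$. It therefore commutes with this transfer too, and with the identification \eqref{eq:shift}. By Theorem \ref{theorem:r}(3),
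\[
\ell_k(x)(G)=\sum_{\chi:G\to T}\kappa(\phi\,\sigma_\chi^*X).
\]

The mark of $\phi\,\sigma_\chi^*X$ at $U$ is the mark of $X$ at $W=\sigma_\chi(U\times G)$. Here $W\cap G=\chi^{-1}U$ and $\overline W=U\chi(G)$. By \eqref{eq:tensor}, the logarithm of this mark is
\[
\frac{|D|}{|U\chi(G)|}\log x(\chi^{-1}U).
\]
Now apply Proposition \ref{proposition:kappa}.
\end{proof}

\begin{corollary}\label{corollary:triangular}
\begin{enumerate}
\item The mark $\ell_k(x)(H)$ is a linear combination of the numbers $\log x(H')$ with $H'\leq H$. If $H$ is not cyclic, the coefficient of $\log x(H)$ is a unit.
\item The map $\ell_k$ is zero on $\pi_0$.
\item Let $p=2$ and $V=\Z/2\times\Z/2$. Let $\delta\in\A(V)$ be the element with mark $2$ at $V$ and all other marks zero. Then $\ell_k(1+[V])$ is a $2$-adic unit times $\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $d$ be the minimal number of generators of $H$. The terms with $\chi^{-1}U=H$ are those with $\chi(H)\subseteq U$, and there are $|U|^d$ such $\chi$. So the coefficient of $\log x(H)$ is $\gamma\sum_U\mu(U)|U|^{d-1}$. By \eqref{eq:binomial} this is a unit if $d\geq2$, and zero if $d=0$. This proves (1) and (2).

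For (3), note first that $\delta$ exists: it is $2+[V]$ minus the three orbits of size two. The unit $x=1+[V]$ has mark $5$ at the trivial group and mark $1$ elsewhere. If $H\leq V$ has rank $d$, the number of $\chi$ with $\chi^{-1}U=1$ is $\prod_{a<d}(2^k-2^a|U|)$. Thus
\[
\ell_k(x)(H)=\gamma\,\frac{\log5}{|H|}\sum_U\frac{\mu(U)}{|U|}\prod_{a<d}\big(2^k-2^a|U|\big).
\]
By \eqref{eq:binomial} the sum is zero for $d\leq1$. For $d=2$ it equals $2\sum_U\mu(U)|U|$, which is twice a unit. Since $(\log5)/4$ is a unit, the claim follows.
\end{proof}

\section{The Cokernel of $J$}

We now turn the algebra of \S3 into a statement about homotopy groups.

\begin{theorem}\label{theorem:cok}
For $k\geq5$ and $n\geq1$, the map $\ell_k$ carries the subgroup $\pi_nc$ of $\pi_ngl_1S$ isomorphically onto the subgroup $\pi_nc$ of $\pi_nS$.
\end{theorem}

Since $C$ is $K(1)$-acyclic, every pointed map $C\to\Omega^\infty L$ is null. So we can choose a map $f$ making the square
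\[
\xymatrix{
C\ar[r]^f\ar[d]_{1+i} & C\ar[d]^i\\
SG\ar[r]^{\ell_k} & Q_0S^0
}
\]
commute up to homotopy. We must show that $f$ is an equivalence, and we will test this on classifying spaces.

\subsection{An ideal in the Burnside ring}

Let $\K(G)$ be the kernel of the ring map $\A(G)\to L^0(BG)$. It is the image of $i_*:[BG,C]\to\A(G)$, and $i_*$ is injective by Theorem \ref{theorem:sullivan}. So we may identify $[BG,C]$ with $\K(G)$, and then
\[
f_*(a)=\ell_k(1+a).
\]
In particular, $\ell_k(1+\K(G))\subseteq\K(G)$.

An element of $\K(G)$ maps to zero in the complex $K$-theory of $BG$, so its permutation character vanishes. In other words, its marks at cyclic subgroups are zero. It follows that all its marks are divisible by $p$, and that $1+\K(G)$ is a group.

\begin{lemma}\label{lemma:torsion}
The logarithm is injective on $1+\K(G)$.
\end{lemma}

\begin{proof}
For odd $p$ this is clear, since $\log$ is injective on $1+p\Z_p$. Let $p=2$, and suppose that $x\neq1$ lies in the kernel. Its marks are all $\pm1$. After restricting to a minimal subgroup with mark $-1$, we may assume that $x(G)=-1$ and that $x(H)=1$ for all proper $H$. In particular $G$ is not cyclic.

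Let $\Phi$ be the Frattini subgroup of $G$, and let $W=\mathbb{R}[G/\Phi]$. The dimension of $W^H$ is $[G:H\Phi]$, which is odd exactly when $H=G$. So $x$ is the class of the equivariant self-map $-1$ of the sphere $S^W$. This map is linear and preserves orientation, so $x:BG\to SG$ factors through $SO$, and hence through $\operatorname{Im}J$. It also factors through $C$. By Theorem \ref{theorem:sullivan} it is null, which is a contradiction.
\end{proof}

\begin{proposition}\label{proposition:onto}
The map $\ell_k:1+\K(G)\to\K(G)$ is bijective.
\end{proposition}

\begin{proof}
Write $\K=\K(G)$. Since $\K$ is an ideal, $\K\otimes\Q$ consists of all functions supported on some set of conjugacy classes of subgroups. None of these subgroups is cyclic.

For $N$ large, $\log$ is a bijection from $1+p^N\K$ to $p^N\K$. Two elements $1+a$ and $1+b$ of $1+\K$ lie in the same coset of $1+p^N\K$ exactly when $a-b\in p^N\K$. Together with Lemma \ref{lemma:torsion}, this gives
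\[
[\log(1+\K):p^N\K]=[1+\K:1+p^N\K]=[\K:p^N\K].
\]
So $\log(1+\K)$ and $\K$ are lattices of the same volume in $\K\otimes\Q$.

By Theorem \ref{theorem:formula} we have $\ell_k=M\circ\log$ for a linear map $M$. It preserves $\K\otimes\Q$, because it takes the first lattice into the second. By Corollary \ref{corollary:triangular}(1), its matrix on this subspace is triangular with units on the diagonal. So $M$ is injective there and preserves volume. Therefore it takes the first lattice onto the second.
\end{proof}

\subsection{From classifying spaces to homotopy groups}

\begin{proof}[Proof of Theorem \ref{theorem:cok}]
By the Barratt--Priddy--Quillen theorem, every homology class of $Q_0S^0$ comes from the classifying space of a symmetric group, and hence from that of its Sylow $p$-subgroup. The space $C$ is a retract of $Q_0S^0$. So every class in $H_*C$ is in the image of a map $BG\to C$, for some finite $p$-group $G$.

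By Proposition \ref{proposition:onto}, each such map factors through $f$. Thus $f$ is onto in homology. The homology of $C$ is finite in each degree, so $f$ is a homology isomorphism. Since $C$ is simply connected and its homotopy groups are finite $p$-groups, $f$ is an equivalence.
\end{proof}

\section{Building the Logarithm}

\subsection{The homotopy type of $gl_1S$}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We first construct $\ell$. For a connective spectrum $Y$, the fiber of $\Sigma^\infty\Omega^\infty\Sigma^kY\to\Sigma^kY$ is $2k$-connective. So the $k$-fold delooping of $\ell_k$ determines a map of spectra
\[
\tau_{\leq n}gl_1S\longrightarrow\tau_{\leq n}S\qquad(n<k),
\]
whose underlying map of spaces is the truncation of $\ell_k$. It is zero on $\pi_0$ by Corollary \ref{corollary:triangular}(2).

For fixed $n$ there are only finitely many homotopy classes of maps with this property. Indeed, they lift to $\tau_{[1,n]}S$, which has finite homotopy groups, and $gl_1S$ has finite mod $p$ cohomology in each degree. The classes which arise from infinitely many $k$ therefore form an inverse system of nonempty finite sets. Choose a compatible family, and lift it to a map $\ell:gl_1S\to S$. Then
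\begin{equation}\label{eq:agree}
\text{for each $n$ there is a $k>n$ with $k\geq 5$ and }\tau_{\leq n}\Omega^\infty\ell\simeq\tau_{\leq n}\ell_k .
\end{equation}
By Theorem \ref{theorem:cok}, the map $\ell$ restricts to an automorphism of $\pi_nc$ for all $n\geq1$.

Now apply $K(1)$-localization to $\ell$. This gives the square in the statement, for some $\varepsilon\in[L,L]=\pi_0L$. Since $\ell$ is zero on $\pi_0$, we have $\varepsilon\cdot\lambda(1+p)=0$. By Lemma \ref{lemma:lambda}(2), $\varepsilon$ is torsion. Hence $\varepsilon=0$ for odd $p$.

Let $p=2$, and take $V$ and $\delta$ as in Corollary \ref{corollary:triangular}(3). The unit $1-\delta$ is nontrivial and has logarithm zero, so $\delta\notin\K(V)$ by Lemma \ref{lemma:torsion}. Thus $\delta$ is nonzero in $L^0(BV)$. This group is the limit of the groups $L^0(Z)$ over the finite skeleta $Z$ of $BV$, since the $L$-cohomology groups of these skeleta are compact in degrees $0$ and $-1$. So $\delta$ is nonzero in some $L^0(Z)$. By \eqref{eq:agree} and Corollary \ref{corollary:triangular}(3), the restriction of $\ell(1+[V])$ to $Z$ is a unit times $\delta$. It follows that $gl_1S\to S\to L$ is essential, and so $\varepsilon=\omega$.

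It remains to compare $gl_1S$ with $P$. For $n\geq2$, the unit $S\to L$ is onto on $\pi_n$ and $\pi_{n+1}$. With Lemma \ref{lemma:lambda}(1), this gives a map of short exact sequences
\[
\xymatrix{
0\ar[r] & \pi_nc\ar[r]\ar[d]^{\ell} & \pi_ngl_1S\ar[r]^{\lambda}\ar[d] & \pi_nL\ar[r]\ar@{=}[d] & 0\\
0\ar[r] & \pi_nc\ar[r] & \pi_nP\ar[r] & \pi_nL\ar[r] & 0 .
}
\]
So the middle map is an isomorphism.

For odd $p$, both spectra have trivial $\pi_1$, and $\pi_0P=\pi_0L=\Z_p$. By Lemma \ref{lemma:lambda}(2), the map $\Z_p^\times\to\Z_p$ is onto with kernel $\mu_{p-1}$.

For $p=2$, the map $(\omega,1):\pi_nL\oplus\pi_nS\to\pi_nL$ is onto for $n=1,2$. Hence for $n=0,1$ the group $\pi_nP$ consists of the pairs $(a,b)$ with $\omega a=b$ in $\pi_nL$. In these degrees $\pi_nS$ injects into $\pi_nL$ and meets the multiples of $\omega$ only in zero. So $b=0$ and $\omega a=0$. That is,
\[
\pi_1P=\Z/2\{\eta\omega\},\qquad\pi_0P=2\Z_2\oplus\Z/2\{\omega\}.
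\]
By Lemma \ref{lemma:lambda}, $\lambda(\eta)=\eta\omega$ and $\lambda(-1)=\omega$, while $\lambda(5)$ is twice a unit modulo torsion. So $gl_1S\to P$ is an isomorphism on $\pi_1$ and $\pi_0$ too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:cok}]
The map $\lambda$ factors through $gl_1L$. So the square induces a map $c_\otimes\to\fib(S\to L)$, which lifts to $c$. On homotopy groups it is the restriction of $\ell$ to $\pi_*c$, so it is an equivalence.

For odd $p$ we have $\varepsilon=0$, so $P\simeq L\vee\fib(S\to L)$ and $\tau_{\geq0}P\simeq j\vee c$. The summand $\mu_{p-1}$ of $\pi_0$ has order prime to $p$, so it splits off $gl_1S$ as an Eilenberg--Mac Lane spectrum.
\end{proof}

\subsection{Examples: Thom spectra over the classical spaces}

\begin{proof}[Proof of Theorem \ref{theorem:thom}]
We first check that the spectrum $F(X,S)$ of maps from $X$ to $S$ is zero. The spectrum $K$ is $H\F_p$-acyclic and $S$ is $H\F_p$-local, so $F(K,S)=0$. By a theorem of Margolis \cite{Mar}, $F(H\F_p,S)=0$. The spectrum $(\tau_{<n}K)/p$ is a colimit of finite extensions of suspensions of $H\F_p$, so $F(\tau_{<n}K,S)=0$. The claim follows.

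Since $X$ is simply connected, Theorem \ref{theorem:main} gives $[X,\Sigma gl_1S]=[X,\Sigma P]$. The $K(1)$-localization of $X$ is $K$. The class $\varepsilon$ acts as zero on the $K$-module $F(K,L)$, because $\pi_0K$ is torsion free. The pullback square therefore yields a short exact sequence
\[
0\longrightarrow[K,L]\longrightarrow[X,\Sigma gl_1S]\stackrel{\lambda}{\longrightarrow}[K,\Sigma L]\longrightarrow0 .
\]
In particular, the middle group is independent of $n$, and we may take $n=2$.

Let $g$ be a topological generator of $\Z_p^\times/\{\pm1\}$. Then $L$ is the fiber of $1-\psi^g$ on $KO_p$, and
\[
\pi_*F(KO_p,KO_p)=\pi_*KO_p[[\Z_p^\times/\{\pm1\}]];
\]
see \cite[\S2.2]{Wil}. On this module $1-\psi^g$ is injective, with cokernel $\pi_*KO_p$. So $F(KO_p,\Sigma L)\simeq KO_p$, generated by the boundary map $\partial$. Since $KU\simeq KO\wedge C\eta$, we also get $F(KU_p,\Sigma L)\simeq KU_p$. In both cases $[K,\Sigma L]=\Z_p$ and $[K,L]=\pi_1K$. The latter group is $\Z/2$ in the real case at $p=2$, and zero otherwise.

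The map $\lambda J$ is nonzero on $\pi_{2p-2}$, and $\pi_{2p-3}L$ has exponent $p$. For odd $p$ the image is generated by $\alpha_1$, and for $p=2$ by $\eta\omega$. So $\lambda J$ is not divisible by $p$, and it generates $[K,\Sigma L]$. This proves (1).

We have $\partial\psi^q=\partial$, and the complex $J$-homomorphism factors through realification, which commutes with $\psi^q$. So $\psi^q$ acts trivially on the quotient in the exact sequence. This proves (2) outside the exceptional case. In the exceptional case $\psi^q$ also acts trivially on the subgroup $\Z/2$, so its square acts trivially on the whole group. If $q\equiv\pm1\pmod8$, then $q$ or $-q$ is a square in $\Z_2^\times$, and $\psi^{-1}$ is the identity of $KO_2$.
\end{proof}

\begin{thebibliography}{LMM}

\bibitem[AHR]{AHR} M. Ando, M. J. Hopkins and C. Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

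\bibitem[BK]{BK} P. Bhattacharya and N. Kitchloo, \emph{The stable Adams conjecture and higher associative structures on Moore spectra}, Ann. of Math. 195 (2022).

\bibitem[BSY]{BSY} R. Burklund, T. M. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[Car]{Car} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

\bibitem[CDD]{CDD} G. Carlsson, C. L. Douglas and B. I. Dundas, \emph{Higher topological cyclic homology and the Segal conjecture for tori}, Adv. Math. 226 (2011).

\bibitem[Cml]{Cml} S. Carmeli, \emph{On the strict Picard spectrum of commutative ring spectra}, Compos. Math. 159 (2023).

\bibitem[CNY]{CNY} S. Carmeli, T. Nikolaus and A. Yuan, \emph{Maps between spherical group rings}, preprint, 2024.

\bibitem[tD]{tD} T. tom Dieck, \emph{Transformation groups and representation theory}, Lecture Notes in Math. 766, Springer, 1979.

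\bibitem[Fes]{Fes} M. Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology 26 (1987).

\bibitem[Fri]{Fri} E. M. Friedlander, \emph{The infinite loop Adams conjecture via classification theorems for $\mathcal{F}$-spaces}, Math. Proc. Cambridge Philos. Soc. 87 (1980).

\bibitem[HS]{HS} L. Hodgkin and V. Snaith, \emph{The $K$-theory of some more well-known spaces}, Illinois J. Math. 22 (1978).

\bibitem[LMM]{LMM} L. G. Lewis, J. P. May and J. E. McClure, \emph{Classifying $G$-spaces and the Segal conjecture}, in Current trends in algebraic topology, CMS Conf. Proc. 2, 1982.

\bibitem[LMS]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[LL]{LL} Z. Li and K. Luecke, \emph{The spectrum of strict units of topological modular forms}, arXiv:2607.27124.

\bibitem[Mad]{Mad} I. Madsen, \emph{On the action of the Dyer--Lashof algebra in $H_*(G)$}, Pacific J. Math. 60 (1975).

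\bibitem[MM]{MM} I. Madsen and R. J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton, 1979.

\bibitem[Mar]{Mar} H. R. Margolis, \emph{Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. 43 (1974).

\bibitem[MS]{MS} A. Mathew and V. Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).

\bibitem[May]{May} J. P. May, with contributions by F. Quinn, N. Ray and J. Tornehave, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

\bibitem[MSZ]{MSZ} J. P. May, V. P. Snaith and P. Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. 40 (1989).

\bibitem[MP]{MP} H. R. Miller and S. B. Priddy, \emph{On $G$ and the stable Adams conjecture}, in Lecture Notes in Math. 658, Springer, 1978.

\bibitem[Oli]{Oli} R. Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Series 132, Cambridge, 1988.

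\bibitem[Rav]{Rav} D. C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

\bibitem[Rez]{Rez} C. Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Sen]{Sen} A. Senger, \emph{Obstruction theory and the level $n$ elliptic genus}, arXiv:2203.13743.

\bibitem[Wil]{Wil} D. Wilson, \emph{Orientations and topological modular forms with level structure}, arXiv:1507.05116.

\end{thebibliography}
\end{document}
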